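\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\n}[1]{\|{#1}\|}

\title{A density theorem for sets with doubling $K$ in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finite subset $A$ of any group with $|A^2|\le K|A|$ has density at least $K^{-1-\eps}$ on a translate of a coset nilprogression of rank $O_\eps(\log K)$ and size $\gg_{K,\eps}|A|$. The exponent of the density and the order of the rank are both best possible, and the result appears to be new already for sets of integers. The main new tool is a dimension-free inequality for the Fisher information of a sum.
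\end{abstract}

\maketitle

\section{Introduction}

Our subject is the local structure of sets with small doubling. For finite, non-empty subsets $A,B$ of a group $G$, write $AB=\{ab:a\in A,\ b\in B\}$ and $A^2=AA$, and call $|A^2|/|A|$ the doubling of $A$. In $\ZZ$, the basic sets with small doubling are the \emph{$d$-dimensional progressions}
\[ \{a_0+n_1u_1+\dots+n_du_d \ : \ |n_i|\le N_i \ \ (1\le i\le d)\}, \]
which are \emph{proper} when these sums are distinct. In a general group, let $P(u_1,\dots,u_d;N_1,\dots,N_d)$ be the set of words which use $u_i^{\pm1}$ at most $N_i$ times for each $i$. A \emph{coset nilprogression of rank $d$} is a set
\begin{equation}\label{nilprog}
P=H\cdot P(u_1,\dots,u_d;N_1,\dots,N_d),
\end{equation}
where $H$ is a finite subgroup normalised by the $u_i$, and the $u_i$ generate a nilpotent group modulo $H$. The analogue of properness is \emph{normal form}, recalled in Appendix \ref{app}.

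By Freiman's theorem in $\ZZ$, and the theorem of Breuillard--Green--Tao \cite{BGT} in general, a set $A$ with doubling $K$ has density $\gg_K1$ on a translate of such a $P$, with rank $O_K(1)$ and $|P|\gg_K|A|$. Green \cite[Problem 30]{Gr} asked for structure in $\ZZ$ which accounts for the actual value of $K$. Jing--Mudgal \cite{JM} identify the density of $A$ on $P$ as the heart of that problem, which suggests the following question.

\begin{Question}\label{q}
Let $A$ have doubling $K$. What density must $A$ attain on a progression of size $\gg_K|A|$, and how small can the rank of this progression be?
\end{Question}

Two examples limit the possible answers. A random subset of $\{1,\dots,N\}$ of density $2/K$ has doubling $K+o(1)$, and its density is at most $2/K+o(1)$ on every large progression of bounded dimension. In $\ZZ/p\ZZ$, the same construction gives $1/K$ in place of $2/K$. Next, the box $\{1,\dots,N\}^r\subset\ZZ^r$ has doubling below $2^r$, and it meets each progression of dimension less than $r$ in at most $N^{r-1}$ points. So one cannot guarantee density above $1/K$ in general, density above $2/K$ in torsion-free groups, or rank below $\lfloor\log_2K\rfloor$.

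Precise answers are known in $\ZZ$ for small $K$. Eberhard--Green--Manners \cite{EGM} obtained density greater than $1/2$ on a $1$-dimensional progression when $|A-A|\le(4-\eps)|A|$. For doubling $4+\delta$, Jing--Mudgal \cite{JM} obtained either density $1/2-\eps$ in dimension one or density $1-\eps$ in dimension two. Our main result determines the exponent of the density and the order of the rank, for all $K$ and in all groups.

\begin{theorem}\label{main}
Let $K\ge2$ and $0<\eps\le1$. Let $A$ be a finite, non-empty subset of a group $G$ with $|A^2|\le K|A|$ or $|AA^{-1}|\le K|A|$. Then there are $g\in G$ and a coset nilprogression $P\subseteq G$, of rank at most $10^4\eps^{-2}\log K$ and in $O_{K,\eps}(1)$-normal form, such that
\[ |P|\gg_{K,\eps}|A| \ \ \text{and} \ \ \frac{|A\cap gP|}{|P|}\ge\frac{1}{K^{1+\eps}}. \]
If $G$ is torsion-free, the density can be taken to be at least $2/K^{1+\eps}$.
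\end{theorem}

For the integers this reads as follows.

\begin{Corollary}\label{integers}
Let $K\ge2$ and $0<\eps\le1$, and let $A\subset\ZZ$ be finite and non-empty with $|A+A|\le K|A|$ or $|A-A|\le K|A|$. Then there is a proper progression $P$ of dimension $O(\eps^{-2}\log K)$ with
\[ |P|\gg_{K,\eps}|A| \ \ \text{and} \ \ |A\cap P|/|P|\ge2K^{-1-\eps}. \]
\end{Corollary}

Choosing $\eps=\delta/\log K$ with $0<\delta\le1/2$, we reach the sharp density $(1-\delta)2/K$ in dimension $O(\delta^{-2}\log^3K)$. Our methods also carry the theorem of Jing--Mudgal from $\ZZ$ to all torsion-free groups.

\begin{Corollary}\label{four}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $A$ be a finite, non-empty subset of a torsion-free group with $\min\{|A^2|,|AA^{-1}|\}\le(4+\delta)|A|$. Then there is a set $P$ with $|P|\gg_\eps|A|$ such that either
\begin{enumerate}
\item $P=\{gu^{n}:|n|\le N\}$ and $|A\cap P|/|P|\ge1/2-\eps$, or
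\item $P=\{gu_1^{n_1}u_2^{n_2}:|n_i|\le N_i\}$ is proper, $u_1u_2=u_2u_1$, and $|A\cap P|/|P|\ge1-\eps$.
\end{enumerate}
\end{Corollary}

Let us compare Theorem \ref{main} with earlier bounds, beginning with abelian groups. The Freiman--Bilu theorem, see \cite{GT}, has dimension $O(\log K)$ but no polynomial density. Sanders' Bogolyubov--Ruzsa lemma \cite{Sa} gives density $K^{-O(1)}$ in dimension $\log^{O(1)}K$; for recent improvements see Hosseini--Kelley--Lovett \cite{HKL}. Raghavan \cite{Ra} obtains density $\exp(-O_\eps(\log^{1+\eps}K))$ on a convex progression of dimension $O_\eps(\log^{1+\eps}K)$. Gowers--Green--Manners--Tao \cite{GGMT} place a $K^{-O(1)}$ proportion of any set $A\subset\ZZ^D$ with doubling $K$ in an affine subspace of dimension $O(\log K)$, but this says nothing about density on a progression.

For a $K$-approximate subgroup $A$ of an arbitrary group, Breuillard--Green--Tao \cite[Theorem 2.12]{BGT} find a large coset nilprogression of rank $O(K^2\log K)$ in $A^{12}$, and one of rank $O(\log K)$ in $A^{O_K(1)}$. These give, respectively, polynomial density with large rank, and logarithmic rank with no explicit density. The recent preprint \cite{Q1} proves quasi-polynomial bounds in their theorem and shows that polynomial covering bounds fail in general groups; see also \cite{Q2}.

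We should also say what is not proved here. The constant in $|P|\gg_{K,\eps}|A|$ is ineffective, so Theorem \ref{main} does not imply the polynomial Freiman--Ruzsa conjecture over $\ZZ$, nor the covering bounds in \cite{Ra,Sa,Q1}. The subset $A\cap P$ in Corollary \ref{integers} visibly has doubling $K^{O_\eps(1)}$, whereas Green asks for $K+\eps$. Finally, we do not know whether the $\eps$ in the exponent can be removed while keeping rank $O(\log K)$.

\subsection*{Proof Ideas}
As in \cite{EGM,JM}, we first pass to a problem on a torus $\TT^n$, with no control over $n$. In place of the arithmetic regularity lemma we use the almost-periodicity theorem of Croot--Sisask \cite{CS} and the Lie models of Hrushovski \cite{Hr} and Breuillard--Green--Tao. This step is arranged to lose only a factor $1+o(1)$ in the doubling.

On the torus, \cite{EGM,JM} rely on Kneser's inequality and its inverse, which give structure only when the doubling there is at most about $2$. Our substitute, Theorem \ref{torus}, works for all doubling constants. Suppose that independent random variables $X,Y$ on $\TT^n$ have entropies satisfying $2h(X+Y)-h(X)-h(Y)<\Delta$. We gradually add Gaussian noise to both, with covariance growing at the inverse of their combined Fisher information matrix. If this matrix has rank $r$, then $h(X)+h(Y)$ grows at rate $r/2$. The key inequality, Proposition \ref{fisher}, shows that $h(X+Y)$ grows at rate at most $\sqrt{2r\Delta}$.

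While $r$ is much larger than $\Delta$, the summands therefore gain entropy much faster than their sum does. They cannot overtake the sum, so the rank must fall to $O(\Delta)$ before $h(X+Y)$ has changed much. The kernel of a Fisher information matrix is always the Lie algebra of a subtorus, and this subtorus yields the progression.

Adapting a Gaussian flow to a matrix which evolves with it is an idea from Eldan's stochastic localisation \cite{El}. The proof of Proposition \ref{fisher} combines the projection formula for scores \cite{St}, a resolvent decomposition of the type used by Kipnis--Varadhan \cite{KV}, an integration by parts related to that of Ball--Barthe--Naor \cite{BBN}, and a variant of Herbst's argument.

\subsection*{Outline}
In \S\ref{modelsection} we state the two main ingredients and deduce the results above. The passage to the torus occupies \S\ref{apsection} and \S\ref{transfersection}. We prove the Fisher information inequality in \S\ref{fishersection} and run the heat flow in \S\ref{flowsection}. The results we quote are collected in Appendix \ref{app}.

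\subsection*{Notation}
Subscripts on $O$, $\ll$ and $\gg$ indicate what the implied constants may depend on, and logarithms are natural. The Haar probability measure on $\TT^n$ is $\mu$, and $\mu_W$ is the uniform probability measure on a subtorus or finite set $W$. A random variable $X$ on $\TT^n$ with density $f$ has entropy $h(X)=h(f)=-\int f\log f\,d\mu$. We often use that adding an independent variable cannot decrease entropy. On a discrete group, convolutions and norms are taken with counting measure, and $\delta_t$ is the point mass at $t$.

\section{Torus model lemma}\label{modelsection}

Say that $A$ is \emph{$\alpha$-dense along} a finite symmetric set $P$ if some non-empty $A^*\subseteq A$ satisfies
\[ \min\{|A^*P|,|PA^*|\}\le|A^*|/\alpha. \]

\begin{lemma}\label{average}
Suppose that $A$ is $\alpha$-dense along $P$, and let $Q\subseteq P$ be symmetric and non-empty. Then $A$ has density at least $\alpha$ on a left translate of a conjugate of $Q$.
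\end{lemma}

\begin{proof}
We have $\sum_g|A^*\cap gQ|=|A^*||Q|$, and only $g\in A^*P$ contribute. This settles the case $|A^*P|\le|A^*|/\alpha$. In the other case, we find in the same way a right translate $Qg=g(g^{-1}Qg)$.
\end{proof}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$, and let $A_j\subseteq G_j$ be a sequence of finite, non-empty subsets of groups. For $d\ge0$, let $\alpha_d$ be the supremum of the $\alpha>0$ for which there is a constant $C$ with the following property: for $\omega$-almost all $j$, the set $A_j$ is $\alpha$-dense along a coset nilprogression of rank at most $d$, in $C$-normal form, and of size at least $|A_j|/C$. If there is no such $\alpha$, put $\alpha_d=0$. Our first ingredient bounds these numbers from below by densities on a torus.

\begin{Proposition}\label{model}
Let $K'>K\ge1$, and suppose that $|A_jB_j|\le K|A_j|$ for all $j$, where $B_j\in\{A_j,A_j^{-1}\}$. Then there are integers $m,n\ge0$, compact sets $E,F\subseteq\TT^n$, and Borel functions $0\le f\le1_E$ and $0\le g\le1_F$ with integrals $a\ge b>0$, such that the following hold.
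\begin{enumerate}
\item We have $\mu(E+F)\le2^{-m}K'\sqrt{ab}$. In particular, $2^m\le K'$.
\item For each subtorus $W$ of codimension $k$, both $\n{f*\mu_W}_\infty$ and $\n{g*\mu_W}_\infty$ are at most $\alpha_{m+k}$.
\item If the $G_j$ are torsion-free and $|A_j|\to\infty$, then $m\ge1$.
\end{enumerate}
\end{Proposition}

The second ingredient is an entropic almost-periodicity theorem whose bounds are independent of $n$.

\begin{theorem}\label{torus}
Let $0<\eta\le1$, and let $X,Y$ be independent random variables on $\TT^n$ with bounded densities such that
\[ 2h(X+Y)-h(X)-h(Y)<\Delta. \]
Then there is a subtorus $W$ of codimension at most $72\eta^{-2}\Delta$ such that
\[ h(X+Y+U_W)\le h(X+Y)+\eta\Delta, \]
where $U_W$ is uniform on $W$ and independent of $(X,Y)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d=\lfloor10^4\eps^{-2}\log K\rfloor$. Let $\alpha=K^{-1-\eps}$ in general, and $\alpha=2K^{-1-\eps}$ in the torsion-free case. By Lemma \ref{average}, it is enough to show that $A$ is $\alpha$-dense along a coset nilprogression of rank at most $d$, in $C$-normal form and of size at least $|A|/C$, for some $C=C(K,\eps)$.

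If this is false, take a counterexample $A_j$ for each value $C=j$. Then $\alpha_d\le\alpha$. Also $|A_j|>j$, since every non-empty set is $1$-dense along $\{1\}$. Apply Proposition \ref{model} with $K'=K^{1+\eps/4}$, and let $X,Y$ be independent with densities $f/a$ and $g/b$. Then
\[ h(X)\ge\log a,\qquad h(Y)\ge\log b,\qquad h(X+Y)\le\log\mu(E+F), \]
and so $2h(X+Y)-h(X)-h(Y)\le2\log K'<3\log K$. Theorem \ref{torus}, with $\Delta=3\log K$ and $\eta=\eps/6$, gives a subtorus $W$ of codimension $k\le7776\eps^{-2}\log K$ such that
\[ \log\frac{a}{\n{f*\mu_W}_\infty}\le h(X+U_W)\le h(X+Y+U_W)\le\log(2^{-m}K'a)+\frac\eps2\log K. \]
Since $m\le\log_2K'\le2\log K$, we have $m+k\le d$. Hence
\[ \alpha_d\ge\n{f*\mu_W}_\infty\ge2^mK^{-1-3\eps/4}>\alpha, \]
using $m\ge1$ in the torsion-free case. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integers}]
We have just shown that $A$ is $2K^{-1-\eps}$-dense along a large progression $P$ in $C$-normal form. Dividing each $N_i$ by $C$ gives a proper progression $Q\subseteq P$ with $|Q|\gg_{K,\eps}|P|$, and we apply Lemma \ref{average} to $Q$.
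\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
In a torsion-free group, the subgroup $H$ in \eqref{nilprog} is trivial, and in rank two normal form forces $u_1,u_2$ to commute. Properness is arranged as in the last proof. So we may take $\eps$ small and suppose, for a contradiction, that there is a sequence with $K=4+\delta$, $|A_j|\to\infty$, $\alpha_1\le1/2-\eps$ and $\alpha_2\le1-\eps$. Apply Proposition \ref{model} with $K'=4+2\delta$. Then $m\in\{1,2\}$, and taking $W=\TT^n$ gives $a\le\alpha_m$.

If $m=2$, then $\mu(E+F)\le(1+\delta/2)\sqrt{ab}<a+b$. Kneser's inequality (Lemma \ref{kneser}) forces $\mu(E+F)=1$. Thus $\alpha_2\ge a\ge1-\delta$, which is impossible when $\delta<\eps$.

If $m=1$, then $a\le1/2-\eps$ and $\mu(E+F)\le(2+\delta)a<1$. Kneser's inequality now gives
\[ a+b\le\mu(E)+\mu(F)\le\mu(E+F)\le(2+\delta)\sqrt{ab}. \]
It follows that $b$, $\mu(E)$, $\mu(F)$ and $\mu(E+F)/2$ all equal $(1+O(\delta^{1/2}))a$. For small $\delta$, Lemma \ref{kneser} provides a non-zero character $\chi$ and an interval $I$ with $\mu(E\triangle\chi^{-1}(I))\le\eps a/4$. The mean of $f$ on $\chi^{-1}(I)$ then exceeds $1-\eps$. This set is invariant under the identity component of $\ker\chi$, a subtorus of codimension one. Hence $\alpha_2>1-\eps$, again a contradiction.
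\end{proof}

\section{Preliminary regularisation with almost periods}\label{apsection}

We begin the proof of Proposition \ref{model} by showing that, after discarding a few elements, one can insert a large approximate group in the middle of $AB$ at almost no cost. Recall that an \emph{$M$-approximate group} is a finite symmetric set $H\ni1$ such that $H^2$ is covered by $M$ left translates of $H$.

\begin{lemma}\label{insert}
Let $0<\delta<1$, and let $A,B$ be subsets of a group with $|A|=|B|=N$ and $|AB|\le KN$. Then there are an $O_{K,\delta}(1)$-approximate group $H$ with $|H|\gg_{K,\delta}N$, and sets $A'\subseteq A$ and $B'\subseteq B$ of size at least $(1-\delta)N$, such that
\[ |A'H^4B'|\le(K+\delta)N. \]
\end{lemma}

\begin{proof}
Lemma \ref{tao} gives a symmetric set $H_0\ni1$ with $|H_0|\gg_KN$ such that $AH_0$, $H_0B$ and $H_0^{10}$ have size $O_K(N)$. Let $\gamma$ be small in terms of $K,\delta$, and let $\eta$ be small in terms of $K,\delta,\gamma$.

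We construct sets $T_i\subseteq H_0$ with $|T_i|\gg_{K,\eta,i}N$, starting from $T_0=H_0$. Writing $\nu_i=\mu_{T_i^{-1}}*\mu_{T_i}$, we require that every $t\in(T_{i+1}^{-1}T_{i+1})^8$ satisfies
\begin{align}
\n{\delta_t*\nu_i-\nu_i}_1&\le\eta, \label{ap1}\\
\n{1_A*\delta_t*1_B-1_A*1_B}_2^2&\le\eta|T_i|^2N. \label{ap2}
\end{align}
To see that this is possible, put $\phi=(\delta_t-\delta_1)*1_B$ and $\tilde\phi(x)=\phi(x^{-1})$. Then
\[ \n{1_A*\phi}_2^2=\langle1_{A^{-1}}*1_A,\phi*\tilde\phi\rangle\le2N^{3/2}\n{(\delta_t-\delta_1)*1_B*1_{B^{-1}}}_2. \]
So \eqref{ap2} holds whenever $t$ is a sufficiently good left $\ell^2$-almost period of $1_B*1_{B^{-1}}$. Since $\nu_i$ is supported on $H_0^2$, Cauchy--Schwarz gives \eqref{ap1} whenever $t$ is a sufficiently good left $\ell^2$-almost period of $1_{T_i^{-1}}*1_{T_i}$. We therefore obtain $T_{i+1}$ by applying Lemma \ref{cs} twice, first with $S=H_0$ and then with $S$ equal to the resulting set. Products of eight almost periods are handled by the triangle inequality.

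Let $R_i$ be right convolution by $\nu_i$. This is a self-adjoint operator on $\ell^2$ with $0\le R_i\le1$, and \eqref{ap1} gives $\n{R_{i+1}R_iR_{i+1}-R_i}\le2\eta$. Put $e_i=\langle R_i1_A,1_A\rangle\in[0,N]$ and $f=R_{i+1}1_A$. Then
\[ \frac12\EE_{s\sim\nu_i}\sum_x|f(xs)-f(x)|^2=\n{f}_2^2-\langle R_if,f\rangle\le e_{i+1}-e_i+2\eta N. \]
There is a similar bound for $g=\nu_{i+1}*1_B$, using left convolutions. Adding the two bounds and telescoping, we find $i\le1/\eta$ such that
\begin{equation}\label{flat}
\EE_{s\sim\nu_i}\sum_x\big(|f(xs)-f(x)|^2+|g(sx)-g(x)|^2\big)\le12\eta N.
\end{equation}
Fix this $i$, and put $T=T_{i+1}$ and $H=(T^{-1}T)^2$. Since $|(T^{-1}T)^5|\le|H_0^{10}|\ll_{K,\delta}|T|$, Ruzsa's covering lemma shows that $H$ is an $O_{K,\delta}(1)$-approximate group.

The set $A_0=\{a\in A:f(a)<\gamma\}$ satisfies
\[ \gamma|A_0|\ge\langle1_{A_0}*\nu_{i+1},1_{A_0}\rangle=\n{1_{A_0}*\mu_{T^{-1}}}_2^2\ge|A_0|^2/|AH_0|, \]
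so $|A_0|\le\delta N/2$. Let $A'$ consist of the $a\in A$ such that $f(as)\ge\gamma/2$ with probability at least $9/10$ over $s\sim\nu_i$. Each $a\in A\setminus(A_0\cup A')$ contributes at least $\gamma^2/40$ to \eqref{flat}, so $|A'|\ge(1-\delta)N$. Define $B'$ in the same way using $g(sb)$.

Now let $a\in A'$, $t\in H^4$ and $b\in B'$. As $\nu_i$ is symmetric, \eqref{ap1} shows that for $s\sim\nu_i$ the law of $s^{-1}t$ is within $\eta$ of $\nu_i$. Since $\nu_i\le1/|T_i|$ pointwise,
\[ f*g(atb)=\sum_sf(as)g(s^{-1}tb)\ge|T_i|\,\EE_{s\sim\nu_i}f(as)g(s^{-1}tb)\ge\gamma^2|T_i|/8. \]
On the other hand, $f*g$ is an average of functions $1_A*\delta_{t'}*1_B$ with $t'\in H$. Hence \eqref{ap2} gives $\n{f*g-1_A*1_B}_2^2\le\eta|T_i|^2N$. We conclude that
\[ |A'H^4B'\setminus AB|\le64\eta\gamma^{-4}N\le\delta N. \qedhere \]
\end{proof}

\section{Transference to $\TT^n$}\label{transfersection}

We need the Pr\'ekopa--Leindler inequality in nilpotent groups. This is well known (compare \cite{LM}), and we include the short proof.

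\begin{lemma}\label{pl}
Let $a,b,e$ be bounded, compactly supported, non-negative Borel functions on a simply connected nilpotent Lie group of dimension $m$. If $e(uv)\ge\sqrt{a(u)b(v)}$ for all $u,v$, then $\int e\ge2^m(\int a\int b)^{1/2}$.
\end{lemma}

\begin{proof}
The case $m=0$ is trivial. Otherwise, choose a closed central subgroup $Z\cong\RR$, and let $\bar a,\bar b,\bar e$ be the integrals over its cosets. The Pr\'ekopa--Leindler inequality on $\RR$ gives $\bar e(uv)\ge2(\bar a(u)\bar b(v))^{1/2}$ on the quotient by $Z$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Choose $\delta>0$ with $K''=(K+\delta)/(1-\delta)<K'$. Apply Lemma \ref{insert} to each pair $A_j,B_j$, and let $\mathbf A',\mathbf B',\mathbf H$ be the ultraproducts of the resulting sets. Let $\lambda$ be the Loeb measure obtained from counting measure divided by $|A_j|$.

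Lemma \ref{lie} gives a subgroup $\Gamma$ of the ultraproduct and a good model $\pi:\Gamma\to L$, where $L$ is a connected nilpotent Lie group. It also gives a precompact open neighbourhood $U$ of $1$ with $\pi^{-1}(U)\subseteq\mathbf H^4$. The pushforward $\mu_L$ of $\lambda|_\Gamma$ is non-zero, locally finite and invariant, so it is a Haar measure on $L$.

\emph{Step 1: choosing a pair of cosets.} Since $\lambda(\mathbf A'\mathbf H^4)<\infty$, a maximal disjoint family of sets $x\pi^{-1}(U)$ with $x\in\mathbf A'$ is finite. So $\mathbf A'$ is covered by finitely many left translates of $\pi^{-1}(UU^{-1})$. Let $x$ run over representatives of the finitely many left cosets of $\Gamma$ which meet $\mathbf A'$, and put $\mathbf A_x=\Gamma\cap x^{-1}\mathbf A'$. The closure $E_x$ of $\pi(\mathbf A_x)$ is compact, and the pushforward of $\lambda|_{\mathbf A_x}$ has a Borel density $0\le f_x\le1_{E_x}$. Define $\mathbf B_y=\Gamma\cap\mathbf B'y^{-1}$, $F_y$ and $g_y$ in the same way, using right cosets.

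Suppose that $\pi(z)\in E_xF_y$. We can choose $z_1\in\mathbf A_x$ and $z_2\in\mathbf B_y$ with $\pi(z_1^{-1}zz_2^{-1})\in U$. Therefore
\[ x\pi^{-1}(E_xF_y)y\subseteq\mathbf A'\mathbf H^4\mathbf B'. \]
The sets on the left are disjoint when one of $x,y$ is fixed and the other varies. So all row and column sums of the matrix $(\mu_L(E_xF_y))_{x,y}$ are at most $K+\delta$. Put $p_x=\int f_x$ and $q_y=\int g_y$. By Cauchy--Schwarz, and since $\sum p_x$ and $\sum q_y$ are at least $1-\delta$,
\[ \sum_{x,y}\mu_L(E_xF_y)\sqrt{p_xq_y}\le(K+\delta)\Big(\sum_{x,y}p_xq_y\Big)^{1/2}\le K''\sum_{x,y}p_xq_y. \]
We may thus fix $x,y$ with $p_xq_y>0$ and
\begin{equation}\label{pair}
\mu_L(E_xF_y)\le K''\sqrt{p_xq_y}.
\end{equation}

The maximal compact subgroup of the connected nilpotent group $L$ is a central torus $T\cong\TT^n$, and $L/T$ is simply connected. Let $m=\dim L/T$. If $m=0$, then $L$ is compact, and so $\Gamma=\pi^{-1}(L)$ is internal. It is then an ultraproduct of finite subgroups of size $\gg|A_j|$. This proves (3).

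\emph{Step 2: densities along subtori.} Let $W\le T$ be a subtorus of codimension $k$. We claim that
\begin{equation}\label{densities}
f_x*\mu_W\le\alpha_{m+k} \ \ \text{and} \ \ g_y*\mu_W\le\alpha_{m+k} \ \ \text{almost everywhere on } L.
\end{equation}
Let $\pi_W:\Gamma\to L/W$ be the induced map, and let $\bar\mu$ be the pushforward of $\mu_L$ to $L/W$. If the first bound fails, there are $\alpha'>\alpha>\alpha_{m+k}$ and a compact set $Z\subseteq L/W$ of positive measure on which $f_x*\mu_W\ge\alpha'$. Choose a precompact symmetric open neighbourhood $V$ of $1$ in $L/W$ such that $\alpha\bar\mu(ZV^5)<\alpha'\bar\mu(Z)$. Then choose internal sets $\mathbf Z$ and $\mathbf V=\mathbf V^{-1}$ with
\[ \pi_W^{-1}(Z)\subseteq\mathbf Z\subseteq\pi_W^{-1}(ZV) \ \ \text{and} \ \ \pi_W^{-1}(V_0)\subseteq\mathbf V\subseteq\pi_W^{-1}(V), \]
where $V_0\subseteq V$ is a compact symmetric neighbourhood of $1$.

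By compactness, finitely many translates of $\mathbf V$ cover $\mathbf V^2$, so $\mathbf V$ is an ultra approximate group. It has positive measure, it generates $\Gamma$ because $L/W$ is connected, and $\pi_W$ is a good model for it. By Lemma \ref{lie}, the set $\mathbf V^4$ contains an ultraproduct $\mathbf P$ of coset nilprogressions $P_j$ of rank at most $\dim L/W=m+k$, in $C$-normal form for a fixed $C$, with $\lambda(\mathbf P)>0$. The internal set $\mathbf A^*=\mathbf A'\cap x\mathbf Z$ satisfies
\[ \lambda(\mathbf A^*)\ge\alpha'\bar\mu(Z)>\alpha\bar\mu(ZV^5)\ge\alpha\lambda(\mathbf A^*\mathbf P). \]
Hence $A_j$ is $\alpha$-dense along $P_j$ for $\omega$-almost all $j$, contradicting $\alpha>\alpha_{m+k}$. The bound for $g_y$ follows from the mirror image of this argument, since $A_j$ is $\alpha$-dense along $P_j$ whenever $B_j$ is.

\emph{Step 3: choosing a pair of fibres.} For $u\in L/T$, let $a(u)$, $b(u)$ and $e(u)$ be the means of $f_x$, $g_y$ and $1_{E_xF_y}$ on the coset $u$. There are only countably many subtori. So, for $u$ outside a Borel null set, the bounds \eqref{densities} hold almost everywhere on $u$ for every $W$. Redefine $a$ and $b$ to be zero on this null set. By \eqref{pair} and Lemma \ref{pl}, there are $u,v\in L/T$ with
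\[ e(uv)<2^{-m}K'\sqrt{a(u)b(v)}. \]
In particular $a(u),b(v)>0$, so neither $u$ nor $v$ is exceptional. Choose representatives $\tilde u,\tilde v\in L$, and for $t\in T$ put
\[ f(t)=f_x(\tilde ut),\quad g(t)=g_y(t\tilde v),\quad E=T\cap\tilde u^{-1}E_x,\quad F=T\cap F_y\tilde v^{-1}. \]
Writing $T$ additively, we have $\mu(E+F)\le e(uv)$. This gives the first inequality in (1), and the second follows from $\mu(E+F)\ge\max\{\int f,\int g\}$. Part (2) follows from \eqref{densities}. Finally, we interchange $(f,E)$ and $(g,F)$ if necessary to ensure that $\int f\ge\int g$.
\end{proof}

\section{The torus case: A Fisher information inequality}\label{fishersection}

If $X$ has a smooth positive density $f$ on $\TT^n$, its \emph{Fisher information matrix} is
\[ J(X)=J(f)=\int\frac{(\nabla f)(\nabla f)^{\mathsf T}}{f}\,d\mu. \]
For independent $X,Y$ with $J(X)=J(Y)=\mathrm{Id}$, Stam's inequality gives $\tr J(X+Y)\le n/2$. The next result does much better when $h(X+Y)-h(Y)$ is small compared with $n$.

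\begin{Proposition}\label{fisher}
Let $X,Y$ be independent random variables on $\TT^n$ with smooth positive densities. Let $M$ be a positive definite matrix such that $M^{-1}-J(Y)$ is positive semidefinite. Then
\[ \tr\big(MJ(X+Y)\big)^2\le2\big(h(X+Y)-h(Y)\big)\tr\big(MJ(X)\big). \]
\end{Proposition}

\begin{proof}
The substitution $x=M^{1/2}x'$ replaces each matrix $J$ by $M^{1/2}JM^{1/2}$. So we may take $M=\mathrm{Id}$, provided that we work on an arbitrary flat torus. Let $f,g$ be the densities of $X,Y$, and put
\[ S=X+Y,\qquad\rho=\nabla\log f,\qquad\sigma=\nabla\log g,\qquad I=h(S)-h(Y). \]
Thus $I$ is the mutual information of $X$ and $S$. Differentiating $f*g$ gives $\nabla\log(f*g)(S)=\EE[\rho(X)\mid S]$, whence
\begin{equation}\label{score}
\tr J(S)=\EE\big|\EE[\rho(X)\mid S]\big|^2.
\end{equation}

Let $\cL\varphi=f^{-1}\operatorname{div}(f\nabla\varphi)$, and fix $\tau>0$. The operator $1-\tau\cL$ is elliptic, self-adjoint on $L^2(f\,d\mu)$, and bounded below by $1$. So there is a smooth vector field $\psi=(\psi_1,\dots,\psi_n)$ with
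\begin{equation}\label{resolvent}
\rho=\psi-\tau\cL\psi,
\end{equation}
where $\cL$ acts on each coordinate. We estimate the contributions of the two terms to \eqref{score} separately. In what follows, $\rho$, $\psi$ and their derivatives are evaluated at $X$ inside expectations.

We start with $\tau\cL\psi$. Multiplying the $i$th coordinate of \eqref{resolvent} by $\psi_i$ and integrating by parts, we get
\[ \tau\EE|\nabla\psi_i|^2=\EE(\rho_i\psi_i-\psi_i^2)\le\tfrac14\EE\rho_i^2. \]
A second integration by parts moves a derivative from $X$ to $Y$:
\[ \int\operatorname{div}(f\nabla\psi_i)(x)\,g(s-x)\,d\mu(x)=\int f(x)\nabla\psi_i(x)\cdot(\nabla g)(s-x)\,d\mu(x). \]
In other words, $\EE[\cL\psi_i(X)\mid S]=\EE[\nabla\psi_i(X)\cdot\sigma(Y)\mid S]$. By Jensen's inequality, independence and the hypothesis on $J(Y)$,
\begin{equation}\label{rough}
\EE\big|\EE[\tau\cL\psi\mid S]\big|^2\le\tau^2\sum_{i=1}^n\EE\big(\nabla\psi_i\cdot J(Y)\nabla\psi_i\big)\le\tau^2\sum_{i=1}^n\EE|\nabla\psi_i|^2\le\frac\tau4\tr J(X).
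\end{equation}

Next we show that $\psi(X)$ is sub-Gaussian. Let $u\in\RR^n$ and $\varphi=u\cdot\psi$. Multiplying $\varphi-\tau\cL\varphi=u\cdot\rho$ by $e^\varphi$ and integrating by parts on both sides gives
\[ \EE\,\varphi e^\varphi=\EE\big(-u\cdot\nabla\varphi-\tau|\nabla\varphi|^2\big)e^\varphi\le\frac{|u|^2}{4\tau}\EE\,e^\varphi. \]
Applied with $tu$ in place of $u$, this says that $\frac{d}{dt}\log\EE\,e^{tu\cdot\psi}\le t|u|^2/(4\tau)$ for $t>0$. Hence $\log\EE\,e^{u\cdot\psi}\le|u|^2/(8\tau)$.

Let $D(s)$ be the relative entropy of the law of $X$ given $S=s$ with respect to the law of $X$, so that $\EE D(S)=I$. The variational formula for relative entropy gives
\[ u\cdot\EE[\psi\mid S=s]\le D(s)+\frac{|u|^2}{8\tau} \ \ \text{for all } u\in\RR^n. \]
Choosing $u=4\tau\EE[\psi\mid S=s]$ and averaging over $s$, we obtain
\begin{equation}\label{smooth}
\EE\big|\EE[\psi\mid S]\big|^2\le\frac{I}{2\tau}.
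\end{equation}

By \eqref{score}--\eqref{smooth} and the triangle inequality in $L^2$,
\[ \big(\tr J(S)\big)^{1/2}\le\Big(\frac I{2\tau}\Big)^{1/2}+\Big(\frac{\tau\tr J(X)}4\Big)^{1/2}. \]
The infimum of the right hand side over $\tau>0$ is $(2I\tr J(X))^{1/4}$, which proves the proposition.
\end{proof}

\section{The torus case: From heat flow to subtori}\label{flowsection}

We now prove Theorem \ref{torus}. Write
\[ \Phi_0=2h(X+Y)-h(X)-h(Y) \ \ \text{and} \ \ R=72\eta^{-2}\Delta, \]
so that $0\le\Phi_0<\Delta$. It suffices to treat smooth positive densities, and for these to find a subtorus $W$ of codimension at most $R$ with
\begin{equation}\label{goal}
h(X+Y+U_W)\le h(X+Y)+\eta\Phi_0.
\end{equation}
Indeed, in general let $X',Y'$ be obtained by adding small independent non-degenerate Gaussians to $X,Y$. As the variance tends to zero, the densities converge in $L^1$ and stay bounded, so the entropies of $X'$, $Y'$ and $X'+Y'$ converge. Since $h(X+Y+U_W)\le h(X'+Y'+U_W)$ and $\Phi_0<\Delta$, the theorem follows from \eqref{goal} for $X',Y'$.

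So let $X,Y$ have smooth positive densities $f,g$. For a positive semidefinite matrix $Q$, let $\gamma_Q$ be the image in $\TT^n$ of the centred Gaussian measure with covariance $Q$, and put
\[ J_Q=J(f*\gamma_Q)+J(g*\gamma_Q). \]

\begin{lemma}\label{flow}
For every $\delta>0$ there is a positive semidefinite $Q$ such that
\[ \tr\big((J_Q+\delta\,\mathrm{Id})^{-1}J_Q\big)\le R \ \ \text{and} \ \ h(f*g*\gamma_{2Q})\le h(f*g)+\eta\Phi_0. \]
\end{lemma}

\begin{proof}
Uniformly in $Q$, the functions $f*\gamma_Q$ and $g*\gamma_Q$ are bounded away from zero and have bounded derivatives of each order. Moreover, the derivative of $f*\gamma_Q$ in a direction $M$ is $\frac12\sum_{i,j}M_{ij}\partial_i\partial_j(f*\gamma_Q)$, and likewise for $g$. Hence $Q\mapsto J_Q$ is Lipschitz on the positive semidefinite cone. The equation
\[ Q'(t)=M(t):=(J_{Q(t)}+\delta\,\mathrm{Id})^{-1},\qquad Q(0)=0, \]
therefore has a solution for all $t\ge0$; the Picard iterates stay in the cone because the right hand side is positive definite.

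Let $X_t,Y_t$ be independent with densities $f*\gamma_{Q(t)}$ and $g*\gamma_{Q(t)}$, and put
\[ S_t=X_t+Y_t,\qquad r(t)=\tr\big(M(t)J_{Q(t)}\big),\qquad\Phi(t)=2h(S_t)-h(X_t)-h(Y_t). \]
Differentiating and integrating by parts gives de Bruijn's identities
\[ \frac{d}{dt}\big(h(X_t)+h(Y_t)\big)=\frac{r(t)}2 \ \ \text{and} \ \ \frac{d}{dt}h(S_t)=\tr\big(M(t)J(S_t)\big). \]
The matrix $M(t)^{-1}-J(Y_t)$ is positive definite, and $0\le h(S_t)-h(Y_t)\le\Phi(t)$. So Proposition \ref{fisher} gives $\frac{d}{dt}h(S_t)\le(2\Phi(t)r(t))^{1/2}$. At any time when $r(t)\ge R$ and $\Phi(t)\le\Delta$, it follows that
\begin{equation}\label{rates}
\frac{d}{dt}h(S_t)\le\frac\eta6r(t) \ \ \text{and} \ \ \Phi'(t)\le\Big(\frac\eta3-\frac12\Big)r(t)\le-\frac{r(t)}6.
\end{equation}

Let $t_0=\inf\{t\ge0:r(t)\le R\}$. Since $\Phi(0)=\Phi_0<\Delta$, continuity shows that $\Phi$ decreases on $[0,t_0)$ and that \eqref{rates} holds throughout this interval. As $\Phi\ge0$, we get
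\[ Rt_0\le\int_0^{t_0}r(t)\,dt\le6\Phi_0. \]
So $t_0$ is finite, $r(t_0)\le R$, and $h(S_{t_0})-h(S_0)\le\eta\Phi_0$. We take $Q=Q(t_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Let $Q_\delta$ be given by Lemma \ref{flow}. Along some sequence $\delta\to0$, the measures $\gamma_{Q_\delta}$ converge weakly to a probability measure $\gamma$ on $\TT^n$. Then $f*\gamma_{Q_\delta}\to f*\gamma$ and $g*\gamma_{Q_\delta}\to g*\gamma$ in $C^1$. Thus $J_{Q_\delta}$ converges to $J_*=J(f*\gamma)+J(g*\gamma)$, and
\begin{equation}\label{limit}
h(f*g*\gamma*\gamma)\le h(f*g)+\eta\Phi_0.
\end{equation}
The eigenvalues $\lambda_i$ of $J_{Q_\delta}$ satisfy $\sum_i\lambda_i/(\lambda_i+\delta)\le R$. Each eigenvalue with a non-zero limit contributes $1-o(1)$ to this sum, so
\[ \operatorname{rank}J(f*\gamma)\le\operatorname{rank}J_*\le R. \]

A vector $v$ lies in the kernel of $J(f*\gamma)$ exactly when $v\cdot\nabla(f*\gamma)$ vanishes identically. This kernel is therefore the Lie algebra of the closed group of translations which preserve $f*\gamma$. The identity component of that group is a subtorus $W$ of codimension at most $R$. Since $f*\gamma*\mu_W=f*\gamma$, we have
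\[ h(X+Y+U_W)\le h(f*g*\mu_W*\gamma*\gamma)=h(f*g*\gamma*\gamma). \]
Together with \eqref{limit}, this proves \eqref{goal}.
\end{proof}

\appendix

\section{Approximate groups and related results}\label{app}

Here we state the results quoted in the text. The first is due to Tao \cite[Theorem 4.6]{Ta08}.

\begin{lemma}\label{tao}
If $|A|=|B|=N$ and $|AB|\le KN$, then there are an $O_K(1)$-approximate group $H_0$ with $|H_0|\ll_KN$ and a set $X$ of size $O_K(1)$ such that $A\subseteq XH_0$ and $B\subseteq H_0X$.
\end{lemma}

Next is the $\ell^2$-almost-periodicity theorem of Croot--Sisask \cite[Proposition 1.3]{CS}, in its version for left translates.

\begin{lemma}\label{cs}
Let $\eta>0$, and let $S,U,V$ be finite, non-empty subsets of a group with $|SU|\le M|U|$. Then there is $T\subseteq S$ with $|T|\gg_{M,\eta}|S|$ such that
\[ \n{\delta_t*1_U*1_V-1_U*1_V}_2\le\eta|U||V|^{1/2} \ \ \text{for all } t\in T^{-1}T. \]
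\end{lemma}

Following \cite[Definition 2.6]{BGT}, the set \eqref{nilprog} is in \emph{$C$-normal form} if the following conditions hold modulo $H$.
\begin{enumerate}
\item For $i<j$, the commutators $[u_i^{\pm1},u_j^{\pm1}]$ lie in
\[ P\Big(u_{j+1},\dots,u_d;\frac{CN_{j+1}}{N_iN_j},\dots,\frac{CN_d}{N_iN_j}\Big). \]
\item The products $u_1^{n_1}\cdots u_d^{n_d}$ with $|n_i|\le N_i/C$ are distinct.
\item The size of $P$ is within a factor $C$ of $\prod_i(2\lfloor N_i\rfloor+1)$.
\end{enumerate}

By an \emph{internal} set we mean an ultraproduct of finite sets. An \emph{ultra approximate group} $\mathbf H$ is an ultraproduct of $M$-approximate groups $H_j$, with $M$ fixed. A \emph{good model} for $\mathbf H$ by a connected Lie group $L$ is a surjective homomorphism $\pi:\langle\mathbf H\rangle\to L$ with the following properties.
\begin{enumerate}
\item The set $\pi(\mathbf H)$ is precompact, and $\pi^{-1}(U)\subseteq\mathbf H$ for some neighbourhood $U$ of $1$.
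\item If $Z\subseteq V\subseteq L$ with $Z$ compact and $V$ open, then some internal set lies between $\pi^{-1}(Z)$ and $\pi^{-1}(V)$.
\end{enumerate}
The second property is often stated only near the identity; the general case follows by covering $Z$ with finitely many translates. It implies that $\pi$ is Loeb measurable. The first part of the next lemma is Hrushovski's Lie model theorem \cite{Hr}, see also \cite[\S6]{BGT} and \cite{Ta14}. The second part is \cite[Theorem 4.2 and \S9]{BGT}.

\begin{lemma}\label{lie}
Let $\mathbf H$ be an ultra approximate group.
\begin{enumerate}
\item There are an ultra approximate group $\mathbf H'$ with $|H'_j|\gg|H_j|$ and a good model $\pi:\langle\mathbf H'\rangle\to L$ by a connected Lie group such that $\pi^{-1}(U)\subseteq\mathbf H^4$ for some neighbourhood $U$ of $1$.
\item If $\mathbf H$ has a good model by a connected Lie group $L$, then $L$ is nilpotent. Moreover, there is a constant $C$ such that for $\omega$-almost all $j$, the set $H_j^4$ contains a coset nilprogression of rank at most $\dim L$, in $C$-normal form and of size at least $|H_j|/C$.
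\end{enumerate}
\end{lemma}

Our last lemma is used only for Corollary \ref{four}. The inequality is Kneser's \cite{Kn}. The inverse statement follows from Bilu \cite{Bi} when $a$ is below an absolute constant, and from Tao \cite{Ta18} otherwise.

\begin{lemma}\label{kneser}
Non-empty compact sets $E,F\subseteq\TT^n$ satisfy $\mu(E+F)\ge\min\{1,\mu(E)+\mu(F)\}$. Moreover, for each $\eps>0$ there is $\delta>0$, independent of $n$, with the following property. Suppose that $0<a\le1/2-\eps$ and that $\mu(E)$, $\mu(F)$ and $\mu(E+F)/2$ are all within $\delta a$ of $a$. Then there are a non-zero character $\chi:\TT^n\to\TT$ and an interval $I\subseteq\TT$ with $\mu(E\triangle\chi^{-1}(I))\le\eps a$.
\end{lemma}

\end{document}
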